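\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\I}{\mathcal I}
\newcommand{\U}{\mathcal U}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\title{Existence and uniqueness of minimal surfaces\\ with helicoidal ends}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction and preliminaries}

Hoffman, Karcher and Wei discovered that handles can be added to the helicoid \cite{hkw1,hkw2}. Their translation invariant surface ${\cal H}_1$ is one of a family of embedded surfaces, invariant under screw motions of angle $2\pi k$ and of genus one in the quotient. This family was computed in \cite{hwei} and constructed by Hoffman, Weber and Wolf \cite{hww}, who obtained an embedded non-periodic genus-one helicoid by letting $k\to\infty$. Hoffman and White \cite{hw} gave a variational construction for every $k\in(1/2,\infty]$, and a further construction for $k=\infty$ is due to Hoffman, Traizet and White \cite{htw}. All these surfaces contain a vertical and a horizontal line.

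As far as we know, uniqueness has been established only for $k=1$, in \cite{hww} and independently by Ferrer and Mart\'{\i}n \cite{fm}. Alarc\'on, Ferrer and Mart\'{\i}n \cite{afm} later weakened the symmetry hypothesis in that case. The other cases are left open in \cite{hw}, and Bernstein and Breiner \cite{bb2} point out that the non-periodic surfaces of \cite{hww} and \cite{hw} were not known to coincide.

The main theorem of \cite{fm} places ${\cal H}_1$ in a second family. Its fundamental piece is a disk bounded by two vertical segments and four horizontal half-lines, which lie on the faces of a wedge of angle $\beta\pi$. The period problem asks for the two segments to be collinear and to share an endpoint. Ferrer and Mart\'{\i}n prove that it has a solution for $0<\beta\le1$, and that the solution is unique for $\beta=1$. We settle existence and uniqueness for all angles (Theorem \ref{th:angle}).
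\begin{quote}\em
The Ferrer--Mart\'{\i}n period problem has a solution for every $\beta>0$. The solution is unique if and only if $\beta\le2$, and the number of solutions tends to infinity with $\beta$.
\end{quote}
The same uniqueness argument applies to genus-one helicoids (Theorem \ref{th:hel}).
\begin{quote}\em
For every $k\in(1/2,\infty]$ there is, up to rigid motions, exactly one embedded genus-one helicoid of twist $k$ that contains a straight line. In particular, up to similarity, exactly one properly embedded minimal surface of genus one with one end contains a straight line.
\end{quote}
Hence the non-periodic genus-one examples of \cite{hww}, \cite{hw} and \cite{htw} are the same surface. We do not decide whether every embedded genus-one helicoid contains a line. Nor do we claim that the new disks with $\beta>1$ are embedded.

Uniqueness comes from the Jacobi operator, which we study on the Gauss image as in \cite{bdc,mr}. The logarithm of the Gauss map sends each candidate disk onto a plane domain with slits. The support function shows that a solution of the period problem is unstable. A Fourier argument shows that the period map is regular at every unstable disk. Since shortening the slits preserves instability, the unstable disks form a connected set. So the Jacobian of the period map has the same sign at all solutions, and this leaves room for only one.

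Sect.~\ref{s:data} describes Weierstrass data common to both families. The theorems are proved in Sect.~\ref{s:main}, except for four claims about the periods, which are verified in Sect.~\ref{s:app}.

We now fix the terminology. Let ${\cal H}=\{(r\cos t,r\sin t,t)\}$, and let $\sigma_k$ be the vertical screw motion with angle and translation $2\pi k$. A \emph{genus-one helicoid of twist $k$} is a properly embedded minimal surface $\Sigma$ asymptotic to ${\cal H}$ such that either $k=\infty$ and $\Sigma$ is conformally a once-punctured torus, or $\sigma_k(\Sigma)=\Sigma$ and $\Sigma/\sigma_k$ is conformally a twice-punctured torus. We denote the Weierstrass data by $(g,\Phi_3)$ and put $\psi=i\Phi_3$, so that
\begin{equation}\label{e:W}
d(X_1+iX_2)=\tfrac i2\big(g\psi+\overline{\psi/g}\big),\qquad dX_3=\im\psi .
\end{equation}
We use the following known facts.
\begin{itemize}
\item[F.1] The forms $\psi$ and $dg/g$ are meromorphic on the torus, and their difference is holomorphic at the punctures. There $\psi$ has a double pole if $k=\infty$, and simple poles of residues $\pm k$ otherwise \cite{mro,hpr,bb1}. Every properly embedded minimal surface of genus one with one end is similar to a genus-one helicoid of twist $\infty$ \cite{bb1}.
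\item[F.2] If the punctures are placed at $\pm p$ (or at $0$), the involution $u\mapsto-u$ of the torus is induced by a half-turn of $\R^3$ about a horizontal line \cite[Theorem 1.1 and Sect.~3]{bb2}. This is needed only when the given line in $\Sigma$ is not vertical.
\item[F.3] For each $k\in(1/2,\infty]$ there is a genus-one helicoid of twist $k$ containing the $x_3$-axis \cite[Theorem 1.2]{hw}.
\end{itemize}

\section{Determination of the Weierstrass representation}\label{s:data}

\subsection{The underlying complex structure}

For $H>0$ put $T=\pi+iH$, $\Lambda=2\pi\Z+T\Z$, $Q=-e^{-H}$ and
$$\theta(u)=\sin\tfrac u2\prod_{n\ge1}(1-2Q^n\cos u+Q^{2n}),\qquad f=\theta'/\theta .$$
The function $f$ is odd and $2\pi$-periodic, $f(u+T)=f(u)-i$, and $f'+\wp$ is constant. For $0<a<2\pi$ we define, on the strip $0<\im u<H$,
\begin{equation}\label{e:L}
L_a(u)=ia+\log\frac{\theta(u+a)}{\theta(u-a)}
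=-2i\sum_{n\ge1}\frac{\sin na}{n}\,\frac{e^{inu}-Q^ne^{-inu}}{1-Q^n}.
\end{equation}
With $S(u)=T-u$ we have $L_a\circ S=-L_a$ and $L_a(-\bar u)=-\overline{L_a(u)}$. Also $L_{2\pi-a}=-L_a$. Thus $\re L_a=0$ on the vertical sides of the rectangle $[0,\pi]\times[0,H]$. If $a<\pi$, then $\im L_a=a-\pi$ on $[0,a)$ and $\im L_a=a$ on $(a,\pi]$.

\subsection{The height differential and the Gauss map}

Fix $\beta\in(0,\infty]$ and $c>0$. The parameter space is
$$\U=\big\{(q,H):\ c/(\beta+1)<q<\min(c,\pi),\ H>0\big\}.$$
Put $p=(c-q)/\beta$, so that $0\le p<q<\pi$. Let $P=\beta L_p$ if $\beta<\infty$. For $\beta=\infty$ let $P$ be the limit $(c-q)(2f+i)$. On $M=([0,\pi]\times[0,H])\setminus\{p,T-p\}$ we take
\begin{equation}\label{e:data}
G=P+L_q,\qquad g=e^G,\qquad \psi=dP+K\,du,\qquad K=-P'(q).
\end{equation}
We write $G=s+i\varphi$. The unit normal is then $N=(e^{i\varphi}\sech s,\tanh s)$.

The function $P'$ is a real M\"obius function of $\wp$. Since $iH\equiv\pi$ modulo $\Lambda$, it runs once through $\R\cup\{\infty\}$ along the path $iH\to0\to\pi$. It increases along this path and has its pole at $p$. Consequently $\im P'>0$ inside $M$. Moreover, $\psi/du$ is negative on $(p,q)$ and positive on $(0,p)$, on $(q,\pi)$ and on the vertical sides. The zeros of $\psi$ in $M$ are the pole $q$ and the zero $T-q$ of $g$, and all are simple. So \eqref{e:W} defines a minimal immersion $X:M\to\R^3$.

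By \eqref{e:W}, the vertical sides of $M$ are mapped into vertical lines. Along a curve on which $\psi$ is real we have
\begin{equation}\label{e:level}
d(X_1+iX_2)=ie^{i\varphi}\cosh s\;\psi .
\end{equation}
We translate $X$ so that $X\circ S=(X_1,-X_2,-X_3)$ and $X_1=0$ on the vertical sides. Then $X_3=\im(P+K(u-T/2))$. Define
\begin{equation}\label{e:periods}
h=2(c-q)-KH,\qquad d=\re\int_{iH/2}^{\pi+iH/2}g\psi=\frac12\int_{iH/2}^{2\pi+iH/2}g\psi .
\end{equation}
The interval $(p,\pi]$ is mapped onto the horizontal half-line from $(0,d/2,h/2)$ with polar direction $c-\pi/2$. If $\beta<\infty$, the interval $[0,p)$ is mapped onto the horizontal half-line from $(0,-d/2,h/2-\beta\pi)$ with direction $c-\pi/2-\beta\pi$. The image of the top side is obtained by symmetry. In particular, \emph{the lines containing $X(\partial M)$ depend on $(q,H)$ only through $(h,d)$.} The \emph{period problem} is the system $h=d=0$ on $\U$.

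We consider two cases:
$$\text{(I)}\quad c=\pi,\ \ 0<\beta\le\infty;\qquad\qquad\text{(II)}\quad c=(\beta+1)\pi/2,\ \ 0<\beta<\infty .$$
Case (I) gives the data of \cite{hwei,hww}. Case (II) gives, up to similarity, the data of \cite{fm} in a flat coordinate. In terms of the parameters $a,b,\rho$ used there, $H$ is determined by $\rho$, and
$$p=\frac\pi2\Big(1-\frac{E(a)}{E(1)}\Big),\quad q=\frac\pi2\Big(1+\frac{E(b)}{E(1)}\Big),\quad E(x)=\int_0^x\frac{dt}{\sqrt{t^4+2t^2\cos\rho+1}} .$$
The relation $E(b)=\beta E(a)$ of \cite{fm} becomes $\beta p+q=c$.

\subsection{The Gauss image}

Put $c'=(\beta+1)\pi-c\in(0,\infty]$ and $m=\min(c,c')$. Let $\Omega_0$ be the interior of
$$\{s\ge0,\ -c'\le\varphi\le c\}\cup\{s\le0,\ -c\le\varphi\le c'\}.$$
Given real numbers $s_0$ and $l$, consider two slits. The first is $\{\varphi=c-\pi,\ s\ge s_0\}$. The second starts at $im$ and has length $|l|$. It points downward if $l\ge0$, and it enters $\Omega_0$ horizontally if $l<0$. Let $\Omega(s_0,l)$ be $\Omega_0$ minus these slits and their images under $G\mapsto-G$. We call $(s_0,l)$ \emph{admissible} if the four slits are disjoint and lie in $\Omega_0\cup\{\pm im\}$, and if $l>0$ when $c=c'$.

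\begin{lemma}\label{l:slit}
The function $G$ maps the interior of $M$ conformally onto $\Omega=\Omega(s_0,l)$ for an admissible pair. The map $(q,H)\mapsto(s_0,l)$ is a homeomorphism from $\U$ onto the set of admissible pairs.
\end{lemma}
\begin{proof}
On $(0,p)$, $(p,q)$ and $(q,\pi)$ we have $\varphi=-c'$, $c-\pi$ and $c$, respectively. Also $s\to+\infty$ along these intervals at $p$ and $q$, and $s=0$ on the vertical sides. So $G(\partial M)$ is, as a chain, the boundary of $\Omega_0$. By the argument principle and the open mapping theorem, $G$ is injective on the interior of $M$, with image $\Omega_0\setminus G(\partial M)$.

The derivative $G'$ is a real rational function of $\wp$ of degree two. It runs from $-\infty$ to $+\infty$ on $(p,q)$, so it has exactly one zero $B$ there, which is simple. This gives the first slit. The other zero also has a real value of $\wp$, so up to symmetry it lies on $\partial M$. This gives the second slit, which must issue from $\pm im$ as described, because $G(\partial M)\subset\overline{\Omega_0}$. If $c=c'$, Rolle's theorem puts this zero inside a vertical side, so $l>0$. The pair is admissible because the image is connected. It depends continuously on $(q,H)$.

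Conversely, let $(s_0,l)$ be admissible. The domain $\Omega(s_0,l)$ is simply connected, and its prime end boundary contains two maximal vertical arcs. There are a unique $H$ and a unique conformal map from the rectangle onto this domain taking the right side to the upper arc and the left side to the lower arc. By uniqueness, the map is odd under $S$. Let $p<q$ be the points of the bottom side that go to infinity.

Suppose $\beta<\infty$. The difference between this map and $\beta L_p+L_q$ is bounded. Its real part vanishes on the vertical sides, and its imaginary part is constant on each horizontal side. So it is constant, and being odd it is zero. This also gives $\beta p+q=c$. If $\beta=\infty$, then $p=0$ and the map has a simple pole there with some residue $2A>0$. The same argument applies to $A(2f+i)+L_q$ and gives $A+q=c$.

Thus $(q,H)\mapsto(s_0,l)$ is a continuous bijection. By invariance of domain it is a homeomorphism.
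\end{proof}

\subsection{Genus-one helicoids that contain a line}

\begin{lemma}\label{l:normal}
Let $\Sigma$ be a genus-one helicoid of twist $k$ containing a straight line. Up to a rigid motion, $\Sigma$ is generated by Schwarz reflection from a solution of the period problem in case {\rm(I)} with $\beta=k$.
\end{lemma}
\begin{proof}
The half-turn about the line preserves $\Sigma$, and hence ${\cal H}$. As $\Sigma$ is asymptotic to ${\cal H}$, the line is the axis or a ruling of ${\cal H}$. In the second case the half-turn induces a reflection of the torus in a closed geodesic through all the punctures. The involution in F.2 reverses this geodesic, so the composition of the two is another reflection of the torus. It lifts to a proper rigid motion that preserves the vector $(0,0,1)$ and fixes a curve of $\Sigma$ pointwise. That curve is a vertical line. So in both cases $\Sigma$ contains the axis.

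The half-turn $R$ about the axis induces an antiholomorphic involution of the torus. Its fixed set is a single circle, and it exchanges the ends if $k<\infty$. Hence the torus is $\C/\Lambda$ for some $H$, with $R(u)=-\bar u$. Choose the sign of $u$ so that $x_3$ increases with $\im u$ along the axis. After an imaginary translation of $u$, the end is at $p=0$ if $k=\infty$. Otherwise the ends are at $\pm p$, with $0<p<\pi$ and $g(p)=\infty$.

By F.1, $\psi=dP+K\,du$ with $P=kL_p$ or $P=A(2f+i)$. Since $\psi/du>0$ on the axis, $K$ is real, $A>0$, and $\psi$ has a zero $q'\in(p,\pi)$. The other zero is $-q'$. By the residue theorem for $dg/g$, one of them is a pole of $g$ and the other is a zero. Write the pole as $q\in\{q',2\pi-q'\}$. The function $\log g-P-L_q$ is affine, and its real part vanishes on both vertical sides. So it is an imaginary constant, which we remove by a rotation.

We have obtained \eqref{e:data}, with $c=kp+q$ or $c=A+q$, except that possibly $q>\pi$. Both vertical sides lie on the axis, so $d=0$. If $k=\infty$, then $h=0$ because $\pi\equiv iH$. If $k<\infty$, each vertical side has length $k\pi-h$, and together they cover the axis once modulo $\sigma_k$. So again $h=0$. Thus $(p,\pi]$ and its image under $S$ parametrize the two halves of a line $\ell\subset\{x_3=0\}$.

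It remains to prove that $c=\pi$, which also gives $q<\pi$. An arc of $\{X_3=0\}$ enters $M$ orthogonally at $q'$. The harmonic function $X_3$ has no interior critical points. Near the ends, and near the other boundary points, its zero set lies in $\partial M$. So the arc ends at $T-q'$. Follow the path from $\pi$ to $q'$, then this arc, and then the top side to $iH$. As $\Sigma$ is embedded, the image is a plane Jordan curve made of a segment of $\ell$ and an arc on one side of $\ell$. Its two corners are therefore convex.

Along this path $\psi<0$ away from the corners, so by \eqref{e:level} the unit tangent is $-ie^{i\varphi}$. Let $\varepsilon=1$ if $q<\pi$ and $\varepsilon=-1$ otherwise. The angle $\varphi$ starts at $\varphi_0=c-(1-\varepsilon)\pi$, jumps by $-\varepsilon\pi/2$ at each corner, and ends at $-\varphi_0$. The theorem of turning tangents gives $-2\varphi_0=-2\varepsilon\pi$, that is, $c=\pi$.
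\end{proof}

\section{The complete examples}\label{s:main}

Each solution of the period problem extends by Schwarz reflection to a complete minimal immersion. We begin with uniqueness.

\begin{theorem}\label{th:uniq}
In case {\rm(I)}, and in case {\rm(II)} with $\beta\le2$, the period problem has at most one solution. The Jacobian of $(h,d)$ with respect to $(q,H)$ does not vanish there.
\end{theorem}

The hypotheses of Theorem \ref{th:uniq} are in force in the next three lemmas. By Lemma \ref{l:slit} we may regard functions on $M$ as functions on $\Omega$. A \emph{Jacobi function} is a solution of $\Delta v+2\sech^2\!s\;v=0$, and the index form is
$$\I(v)=\int_\Omega\big(|\nabla v|^2-2\sech^2\!s\;v^2\big)\,ds\,d\varphi .$$
We call $\Omega$ \emph{unstable} if $\I(v)<0$ for some $v\in C_c^\infty(\Omega)$. We call $v$ \emph{even} if $v(-G)=v(G)$.

Fix logarithmic cutoff functions $\chi_n$ of $|G|$, equal to $1$ for $|G|\le n$, with $\int|\nabla\chi_n|^2\to0$. Suppose that $v$ is a Jacobi function smooth on $M$, or the positive part of one, and that $v$ is bounded and vanishes on $\partial M$. Integration by parts gives
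\begin{equation}\label{e:cut}
\I(\chi_nv)=\int v^2|\nabla\chi_n|^2\longrightarrow0 .
\end{equation}

At the end $p$ the form $\psi-dG$ is holomorphic, and $e^{-G/\beta}$ (or $1/G$, if $\beta=\infty$) is a local coordinate. Both depend analytically on $(q,H)$. Hence $\psi/dG-1$ and its derivatives in the parameters at fixed $G$ are $O(|G|^{-2})$. Denoting such a derivative by a dot and integrating \eqref{e:W}, we get near $p$
\begin{equation}\label{e:end}
X_1+iX_2=O(e^s),\quad X_3=\varphi+O(1),\quad \dot X_1+i\dot X_2=O(e^s),\quad \dot X_3=O(1).
\end{equation}

\begin{lemma}\label{l:unst}
If $h=d=0$, then $\Omega$ is unstable.
\end{lemma}
\begin{proof}
The support function $\xi=\langle X,N\rangle$ is a nonzero even Jacobi function. It is bounded above by \eqref{e:end}. It vanishes on the vertical sides and on $(p,\pi]$, and it equals $-\beta\pi\tanh s$ on $(0,p)$. At the branch point $B\in(p,q)$ of $G$ we have $d\xi=\langle X,dN\rangle=0$. By Hopf's boundary lemma, $\xi$ changes sign near $B$.

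Suppose first that $\xi\le0$ on $\partial M$, and assume that $\I\ge0$. By \eqref{e:cut} and the Cauchy--Schwarz inequality, $\I(\xi^+,w)=0$ for every $w\in C_c^\infty(\Omega)$. So $\xi^+$ is a nonnegative Jacobi function, and it is either zero or positive throughout $\Omega$. This contradicts the change of sign.

Otherwise $s<0$ somewhere on $(0,p)$. By Lemma \ref{l:slit} we are then in case (I), with $c'=\beta\pi<\pi$, $l<0$ and $s_0>0$. Write $\tilde v(s,\varphi)=v(s,-\varphi)$. The function $y=\xi+\tilde\xi$ is a Jacobi function on
$$D=\{|\varphi|<c'\}\setminus\{\varphi=0,\ |s|\ge s_0\}\subset\Omega .$$
It is even in each variable and vanishes on the two slits of $D$. For $s>0$,
\begin{equation}\label{e:y}
y(s,\pm c')=\xi(s,c')-\beta\pi\tanh s .
\end{equation}
This tends to $-\beta\pi$ as $s\to\infty$, since $\xi$ vanishes at $u=q$. So $y\not\equiv0$. Near the tip $G(B)=s_0$ we have $y=O(|G-s_0|)$. Hopf's lemma in the coordinate $\sqrt{G-s_0}$ shows that $y$ changes sign in $D^+=D\cap\{s>0\}$.

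The normal $N$ identifies $\Omega^+=\Omega\cap\{s>0\}$ with a subdomain of a hemisphere that omits an open set. Its first Dirichlet eigenvalue thus exceeds $2$. So the Dirichlet problem for Jacobi functions is solvable on $\Omega^+$, and the maximum principle holds on $\Omega^+$ and on $D^+$. Let $z\ge0$ be the Jacobi function on $\Omega^+$ that equals $\xi^+$ on $W=\{s=0,\ |\varphi|<c'\}$ and vanishes on the rest of the boundary. These data are Lipschitz, so the even extension of $z$ belongs to $H^1_0$ of the spherical domain $N(\Omega)$.

Comparing boundary values gives $\xi\le z+\beta\pi\tanh s$ in $\Omega^+$. Together with \eqref{e:y}, this gives $y\le z+\tilde z$ on $\partial D^+$, and so in $D^+$. The inequality is strict in $D^+$, because $y$ takes negative values. Also $z\not\equiv0$, because $y$ takes positive values. So $\xi>0$ somewhere on $W$. At all such points $y=z+\tilde z$, and Hopf's lemma gives $\partial_s(z+\tilde z)>\partial_sy=0$, with derivatives taken from $s>0$. For $\epsilon>0$, Green's formula yields
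$$\I\big(z,(z-\epsilon)^+\big)=-2\int_W(\xi-\epsilon)^+\partial_sz\,d\varphi=-\int_W(\xi-\epsilon)^+\partial_s(z+\tilde z)\,d\varphi .$$
Letting $\epsilon\to0$ we obtain $\I(z)<0$.
\end{proof}

\begin{lemma}\label{l:kernel}
If $\Omega$ is unstable, then every bounded even Jacobi function $v$ on $M$ that vanishes on $\partial M$ is zero.
\end{lemma}
\begin{proof}
For $\eta\in H^1(\R)$ we have
\begin{gather}
\int\big(\eta'^2+(1-2\sech^2\!s)\eta^2\big)=\int(\eta'+\eta\tanh s)^2,\label{e:one}\\
\int\big(\eta'^2-2\sech^2\!s\;\eta^2\big)\ge0\quad\text{if }\eta(0)=0 .\label{e:two}
\end{gather}
The second holds because $\tanh s$ solves the associated equation and vanishes only at $0$.

Let $y\in H_0^1(\Omega)$ be even with bounded support, and extend it by zero. Put $\lambda(y)=\int y(0,\varphi)\,d\varphi$ in case (I), and $\lambda(y)=\int y(0,\varphi)\cos(\varphi/3)\,d\varphi$ in case (II). Suppose that $\lambda(y)=0$.

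In case (I), $y(0,\varphi)=0$ for $|\varphi|\ge\pi$. By \eqref{e:two}, the region $|\varphi|\ge\pi$ contributes a nonnegative amount to $\I(y)$. On $|\varphi|<\pi$, let $y_j(s)$ be the coefficients of $y$ in the normalized basis $\cos(j(\varphi+\pi)/2)$, $j\ge0$. Then $y_0(0)=0$ because $\lambda(y)=0$, and $y_1(0)=0$ because $y$ is even. Using \eqref{e:two} for $j\le1$ and \eqref{e:one} for $j\ge2$, we get
\begin{equation}\label{e:I}
\I(y)\ge\frac14\sum_{j\ne0,2}\int y_j^2\,ds .
\end{equation}

In case (II), $\Omega\subset\{|\varphi|<3\pi/2\}$ because $\beta\le2$. Here we use the normalized basis $\sin(j(\varphi+3\pi/2)/3)$, $j\ge1$. For the same reasons $y_1(0)=y_2(0)=0$, and so
\begin{equation}\label{e:II}
\I(y)\ge\frac19\sum_{j\ne3}\int y_j^2\,ds+\int(y_3'+y_3\tanh s)^2\,ds .
\end{equation}

Since $\Omega$ is unstable, the first eigenfunction of a large symmetric subdomain is an even function $w$ with compact support in $\Omega$ and $\I(w)<0$. For large $n$ we have $\I(w,\chi_nv)=0$ and $\lambda(\chi_nv)=\lambda(v)$. If $\lambda(v)\ne0$, put $y=w-\lambda(w)\chi_nv/\lambda(v)$. Then $\lambda(y)=0$, while $\I(y)<0$ for large $n$ by \eqref{e:cut}. This is impossible, so $\lambda(v)=0$. We may therefore apply \eqref{e:I} or \eqref{e:II} to $\chi_nv$ and let $n\to\infty$.

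In case (I) we obtain $v=a(s)+b(s)\cos\varphi$ for $|\varphi|<\pi$. For large $s$ the function $v$ vanishes at $\varphi=0$ and at $\varphi=\pi$, so $a(s)=b(s)=0$. By analyticity, $v=0$. In case (II) we obtain $v=C\sech s\cos\varphi$. As $v$ vanishes on a vertical slit of positive length, $C=0$.
\end{proof}

\begin{lemma}\label{l:jac}
The Jacobian of $(h,d)$ is nonzero at every point of $\U$ where $\Omega$ is unstable.
\end{lemma}
\begin{proof}
Let $(\dot q,\dot H)$ be a tangent vector with $\dot h=\dot d=0$. The normal variation $v=\langle\dot X,N\rangle$ does not depend on how the surfaces are parametrized. It is an even Jacobi function, and it is bounded by \eqref{e:end}. It vanishes on $\partial M$, since the boundary lines are fixed to first order. By Lemma \ref{l:kernel}, $v=0$.

Now differentiate at fixed $u$; this makes sense because the immersions extend across $\partial M$. We have $\dot X=dX(V)$ for a smooth vector field $V$ on $M$, which we regard as a complex function. It follows that $\dot N=dN(V)$, that is, $\dot G=G'V$. So $V$ is holomorphic. It is bounded, because at each end the pole of $\dot G$ has at most the order of the pole of $G'$.

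The numbers $c$ and $c'$ are fixed. Differentiating the boundary conditions for $G$, we find $\re V=0$ on the vertical sides, $\im V=0$ on the bottom and $\im V=-\dot H$ on the top. Thus $\re V$ is a bounded harmonic function with homogeneous mixed boundary conditions, and it vanishes. Hence $V=0$, $\dot H=0$ and $\dot G=0$. The residue of $\dot G$ at $q$ is $\dot q$, so $\dot q=0$.
\end{proof}

The sign of $h$ depends only on $(p,q,H)$, and $h$ is also defined for $q=\pi$. In Sect.~\ref{s:app} we prove the following.

\medskip\noindent{\sc Claim H.} {\em Fix $0\le p<q\le\pi$. If $q\le\pi/2$, then $h<0$ for all $H$. If $q>\pi/2$, then $h$ has exactly one zero $H=H(p,q)$, and $\partial h/\partial H<0$ there.}

\begin{proof}[Proof of Theorem \ref{th:uniq}]
Shortening the slits enlarges $\Omega$, so it preserves instability. Any two admissible pairs can be shortened continuously, through admissible pairs, to a common one. By Lemma \ref{l:slit}, the set of unstable parameters is connected. By Lemmas \ref{l:unst} and \ref{l:jac}, the Jacobian $J=h_qd_H-h_Hd_q$ is nonzero and has the same sign at all solutions.

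By Claim H, the set $\{h=0\}\subset\U$ is an analytic graph over an interval of values of $q$. The derivative of $d$ along this graph is $-J/h_H$. It has the same strict sign at all zeros of $d$, so there is at most one zero.
\end{proof}

\begin{theorem}\label{th:hel}
For each $k\in(1/2,\infty]$ there is, up to rigid motions, exactly one genus-one helicoid of twist $k$ that contains a straight line. Its Weierstrass data depend real analytically on $k\in(1/2,\infty)$.
\end{theorem}
\begin{proof}
Existence is F.3. Uniqueness follows from Lemma \ref{l:normal} and Theorem \ref{th:uniq}. Analyticity then follows from the implicit function theorem.
\end{proof}

Together with F.1, this gives the statement on one-ended surfaces in the introduction. We turn to case (II).

\begin{theorem}\label{th:angle}
Consider the period problem in case {\rm(II)}.
\begin{itemize}
\item[a)] If $0<\beta\le2$, it has exactly one solution, which depends real analytically on $\beta$.
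\item[b)] If $\beta>2$, it has at least $\max\{2,\lfloor(\beta+2)/4\rfloor\}$ solutions.
\end{itemize}
\end{theorem}

To find solutions, we write $d$ as the real part of a complex period and follow its argument. With $c=(\beta+1)\pi/2$, let
$${\cal P}=\{(\beta,q,H):\ \beta\ge1,\ \pi/2<q\le\pi,\ q<c,\ H\ge H(p,q)\}.$$
This set is simply connected. On it $0<p<\pi/2$, and $K\ge2\beta p/H>0$ by Claim H. We define
$$Z=\int_{-p}^{T-p}g\psi ,$$
integrating inside the strip $0<\im u<H$. The integrand has order $\beta-1\ge0$ at both endpoints, and $Z$ is continuous on ${\cal P}$. The following claims are proved in Sect.~\ref{s:app}.

\medskip\noindent{\sc Claim D.1.} {\em On ${\cal P}$ we have $d=\re Z$ and $Z\ne0$. There is a continuous branch $\Psi$ of $-\arg Z$ with $|\Psi|<\pi/2$ for large $H$.}

\smallskip\noindent{\sc Claim D.2.} {\em Along $H=H(p,q)$, we have $\Psi\to(\beta+1)\pi/2$ as $q\to\pi/2$.}

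\smallskip\noindent{\sc Claim D.3.} {\em If $q=\pi$, then $\Psi<\beta\pi/4$. If moreover $\beta\le4$, then $\Psi<\pi/2$.}

\begin{proof}[Proof of Theorem \ref{th:angle}]
For $\beta\le1$ a solution exists by \cite[Theorem 2]{fm}. Let $\beta>1$. By the claims, on the curve $\{h=0,\ \pi/2<q<\pi\}$ the function $\Psi$ takes every value in $[\beta\pi/4,(\beta+1)\pi/2)$. If $\beta\le4$, it takes every value in $[\pi/2,(\beta+1)\pi/2)$. Each odd multiple of $\pi/2$ so attained gives a solution.

Thus we get $\pi/2$ for $1<\beta\le2$, both $\pi/2$ and $3\pi/2$ for $2<\beta\le4$, and both $3\pi/2$ and $5\pi/2$ for $4<\beta\le6$. In general the first interval has length $(\beta+2)\pi/4$, so it contains at least $\lfloor(\beta+2)/4\rfloor$ such values. This proves existence and part b). The rest of part a) follows from Theorem \ref{th:uniq} and the implicit function theorem.
\end{proof}

\begin{remark}
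The numbers $H$ and $p$ are conformal invariants of the disk with its corners and ends. So different solutions give disks that are not similar. For $\beta\le1$ the unique solution is the one whose fundamental piece is shown to be embedded in \cite[Theorem 3]{fm}.
\end{remark}

\section{Appendix: Technical computations}\label{s:app}

Put $\mu=\pi/H$ and $C_x=\cosh\mu x$. We will use the expansion
\begin{equation}\label{e:series}
L_a'(u)+\frac{2a}H=\mu\sinh(\mu a)\sum_{n\in\Z}\frac1{C_a-(-1)^nC_{u-n\pi}} .
\end{equation}
Both sides are $\Lambda$-periodic and have the same principal parts. For $a<\pi/2$, both have integral zero from $\pi/2$ to $\pi/2+2iH$. This proves \eqref{e:series} for such $a$, and the general case follows by analyticity.

\medskip\noindent{\sc Proof of Claim H.}
By \eqref{e:series}, $h=\beta\pi\sinh(\mu p)F$, or $h=(c-q)\pi\mu F$ if $p=0$, where
$$F=v_{\pi-q}-\sum_a(w_a-v_{a+\pi}),\qquad w_a=\frac1{C_a-C_p},\qquad v_b=\frac1{C_b+C_p}.$$
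Here $a$ runs over the numbers $|q-2\pi j|\ge q$, $j\in\Z$. Every difference $w_a-v_{a+\pi}$ is positive, so
\begin{equation}\label{e:F}
F<v_{\pi-q}+v_{\pi+q}-w_q .
\end{equation}
If $q\le\pi/2$, then
$$w_q-v_{\pi-q}\ge\frac1{C_q-1}-\frac1{C_q+1}=\frac4{C_{2q}-1}>v_{\pi+q},$$
and so $F<0$.

Let $q>\pi/2$. By \eqref{e:F}, $F<0$ for small $\mu$. For large $\mu$ the term $v_{\pi-q}$ dominates, because $\max(\pi-q,p)<q$, and so $F>0$. It now suffices to prove that $\partial_\mu(e^{\mu q}F)>0$.

We have $-\partial_\mu\log v_b\le\max(b,p)$. In particular $e^{\mu q}v_{\pi-q}$ is increasing. Since $x\coth x$ is convex,
$$-\partial_\mu\log w_a=\sum_\pm\frac{a\pm p}2\coth\frac{\mu(a\pm p)}2\ge a\coth\frac{\mu a}2\ge a+2ae^{-\mu a}.$$
Moreover $w_a/v_{a+\pi}\ge(C_{a+\pi}+1)/(C_a-1)>e^{\mu\pi}$. Put $\delta=a-q\ge0$. As $2a\ge\pi\ge q$,
$$-(\partial_\mu+q)w_a>(\delta e^{\mu\pi}+\pi e^{-\mu\delta})\,v_{a+\pi}\ge(\delta+\pi)\,v_{a+\pi}\ge-(\partial_\mu+q)v_{a+\pi}.$$
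The middle inequality uses $e^x\ge1+x$. So each $e^{\mu q}(w_a-v_{a+\pi})$ has negative derivative. \qed

\medskip\noindent{\sc Proof of Claim D.1.}
The glide reflection $\tau(u)=\bar u+T$ preserves the strip, and $g\circ\tau=\bar g$, $\tau^*\psi=\bar\psi$. The path defining $Z$, followed by its image under $\tau$, joins $-p$ to $2\pi-p$. Hence $2d=Z+\bar Z$.

Suppose that $Z=0$, and let $Y(u)=g(u)^{-1}\int_{-p}^ug\psi$. Then $Y\circ\tau=\bar Y$, and $Y$ is $2\pi$-periodic. On each of $(-p,p)$ and $(p-2\pi,-p)$ the argument of $g$ is constant modulo $\pi$. So $Y$ is real on the real axis. It is also bounded near $\pm p$. By reflection, $Y$ extends to a $\Lambda$-elliptic function whose only possible pole is a simple one at $-q$. Therefore $Y$ is constant and $\psi=Y\,dG$. If $q<\pi$, this is impossible because $dG$ has a pole at $q$. If $q=\pi$, it is impossible because $\psi=dG+K\,du$ with $K>0$.

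Finally, \eqref{e:L} shows that $G$ and $P'$ are $O(e^{-H/2})$ on $\im u=H/2$. Since $K\ge2\beta p/H$, we get $d>0$ for large $H$, locally uniformly in $(\beta,q)$. This determines the branch $\Psi$. \qed

\medskip\noindent{\sc Proof of Claim D.2.}
The estimates below are uniform for bounded $\beta\ge1$. As $F=0$, \eqref{e:F} gives $w_q<2/C_p$, and so $e^{\mu(q-p)}>3/2$. Since $q-p\to0$, it follows that $\mu\to\infty$. On the other hand $\pi-q\le p$, so
$$\frac1{2C_p}\le v_{\pi-q}<\sum_aw_a=w_q+O(e^{-\mu\pi}).$$
Hence $\mu(q-p)$ is bounded. Thus $p$ and $q$ are $\pi/2+O(H)$, and $q-p$ is comparable to $H$.

Consider the segments $[0,iH/2]$ and $[-p,\pi-p]+iH/2$, and put $\epsilon(u)=e^{\mu(|\re u|-\pi/2)}$. On them, \eqref{e:series} gives $L_a'+2a/H=\mu(1+O(\epsilon))$ for $a=p,q$. Since $K=2\beta p/H$ and $2c/H=(\beta+1)\mu$, we obtain
$$\psi=\beta\mu(1+O(\epsilon))\,du,\qquad G'=O(\mu\epsilon),\qquad G=G(0)+O(\epsilon)=-ic+O(\epsilon).$$
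The integral of $g\psi$ over the horizontal segment is therefore $\pi\beta\mu e^{-ic}+O(1)$.

We complete the path by two vertical segments of length $H/2$, with endpoints $u_0=-p$ and $u_0=T-p$. On each of them, both $G'$ and $\psi/du$ equal $\beta/(u-u_0)+O(\mu)$. So they contribute $O(1)$. Hence $Z/|Z|\to e^{-ic}$, and $\Psi\to c+2\pi n$ for an integer $n$ independent of $\beta$.

To find $n$, take $\beta=1$. Then $g\psi$ is an elliptic differential with a double pole at $p$ and a double zero at $-q=p-\pi$. It is negative on $(p,q)$. So $g\psi=A(f'(u-p)-f'(\pi))\,du$ with $A>0$, and
$$Z=-A\big(\pi f'(\pi)+i(1+Hf'(\pi))\big).$$
If $\re Z\le0$, then $\im Z<0$. Consequently $-\pi/2<\Psi<\pi$ whenever $\beta=1$, and $n=0$. \qed

\medskip\noindent{\sc Proof of Claim D.3.}
Here $p=(\beta-1)\pi/(2\beta)$. Write $L=L_p$, so that $g=e^{\beta L}$ and $g\psi=dg+Kg\,du$.

We first bound $H$ from below. At $H=H(p,\pi)$ we have
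$$\frac pH=f(\pi-p)=\frac12\tan\frac p2+\sum_{n\ge1}\frac{\sin p}{(-1)^n\cosh nH+\cos p}.$$
Group the terms in consecutive pairs; each pair is negative. For $p\le p_1\le\pi/2$ we deduce
$$\frac1H+\frac{\sin p_1}{p_1}(\sech H-\sech2H)<\frac{\tan(p_1/2)}{2p_1}\le\frac1\pi .$$
So $H>\pi$, and in that range the left side decreases with $H$. For $p_1=\pi/2$ and $H=3.3$ the left side exceeds $0.34>1/\pi$. For $p_1=3\pi/8$ and $H=3.8$ it exceeds $0.29$, while the middle term is less than $0.284$. Thus on ${\cal P}\cap\{q=\pi\}$ we have $H>3.3$, and $H>3.8$ if $\beta\le4$.

By \eqref{e:L},
\begin{equation}\label{e:mid}
L(x+iH/2)=\sum_{n\text{ even}}\frac{2\sin np\,\sin nx}{n\sinh(nH/2)}-i\sum_{n\text{ odd}}\frac{2\sin np\,\cos nx}{n\cosh(nH/2)} .
\end{equation}
Suppose that $\beta\le4$. On this line $|\beta\re L|<0.19$ and $|\beta\im L+A\cos x|<0.02$, where $A=2\beta\sin p/\cosh(H/2)<2.17$. Using the symmetry $S$ and the Bessel function $J_0$, we get
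$$\frac d{\pi K}=\frac1\pi\int_0^\pi\cosh(\beta\re L)\cos(\beta\im L)\,dx\ge J_0(A)-0.02-(\cosh0.19-1)>0,$$
because $J_0(A)\ge J_0(2.17)>0.12$. This holds for all $H\ge H(p,\pi)$. Hence $|\Psi|<\pi/2$ when $\beta\le4$.

For general $\beta$ we use a path of steepest descent. Along $[0,iH]$ the function $\im L$ goes from $p-\pi$ to the larger value $-p$. Its derivative at the top is $L'(iH)=-K/\beta<0$. So it attains its maximum, say $-\alpha$, at an interior point $iy_0$. The zeros of $L'$ are then $\pm iy_0$, and they are simple. By \eqref{e:mid} and $H>3.3$,
$$\alpha\le-\im L(iH/2)<0.76<\pi/4 .$$
Also $\alpha>0$, because $\im L$ is increasing and has mean zero on each horizontal segment across $M$.

Two arcs leave $iy_0$ along which $\im L=-\alpha$ and $\re L$ decreases. One enters $M$, and the other enters the rectangle $[-\pi,0]\times[0,H]$. They cannot return to a vertical side, where $\re L=0$. They cannot meet a horizontal side at a regular point, since there that side is itself a level curve of $\im L$. So they end at $T-p$ and at $-p$, respectively.

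Traverse their union from $-p$ to $T-p$. On the first arc $dL>0$ and $\im L'<0$. On the second arc $dL<0$ and $\im L'>0$. Thus $\im du>0$ throughout, and
$$Z=Ke^{-i\beta\alpha}\int|g|\,du$$
shows that $\Psi-\beta\alpha\in(-\pi,0)+2\pi\Z$. For $\beta\le2$ we know that $-\pi<\Psi-\beta\alpha<\pi/2$. By continuity, $\Psi-\beta\alpha\in(-\pi,0)$ on all of ${\cal P}\cap\{q=\pi\}$. Hence $\Psi<\beta\pi/4$. \qed

\end{document}
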